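\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\pow}{pow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title{A Single Hierarchy for All Tractable Constraint Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite-domain constraint satisfaction problem (CSP) with a weak near-unanimity polymorphism is solved by the singleton version of the $\Z_p$ relaxations on a fixed level. For domains of size $N$, level $N^5$ and the primes $p\le N$ suffice. Consequently, cohomological $k$-consistency solves each of these problems for some $k$, which answers a question of Lichter and Pago, and each of them is definable in fixed-point logic with rank.

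Using a structural theorem of Zhuk, we reduce the claim to nilpotent Mal'tsev algebras of prime power order. For these we show that a level of the $\Z_p$ relaxation is correct even without singletons. This extends the results of Barto, Hadek, and Zhuk on $\mathbf D_4$ and $\Z_{p^2}$ to all finite $p$-groups. We also show that level $p^{\ell-1}$ solves linear equations modulo $p^\ell$, and we confirm their conjecture that $p$ is the least level that works modulo $p^2$.
\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem (CSP) lists some variables, a finite domain for each of them, and some constraints. The question is whether the variables can be given values that meet all the constraints at once. For example, the equations $x+y=1$, $y+z=1$, $x-z=4$ modulo $8$ form an instance with no solution.

Suppose that the constraints must come from a fixed finite template. Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk20} proved that the problem is solvable in polynomial time if the template has a weak near-unanimity (WNU) polymorphism. We call such templates \emph{tractable}; all the others give NP-complete problems. Both algorithms compute with the algebraic structure of the template, and much recent work looks for a simple procedure that does not need it.

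The main candidates combine local consistency with linear equations over the integers. Lichter and Pago~\cite{LP} found a tractable template that defeats several of them, including the proposal of Dalmau and Opr\v sal~\cite{DO}. The cohomological $k$-consistency algorithm of \'O Conghaile~\cite{OC} survived, and they asked whether some tractable template defeats it for every $k$.

There are also partial positive results. Zhuk~\cite{Zhuk25} showed that the singleton BLP+AIP algorithm solves the tractable templates with at most seven elements, but fails on coset constraints over the $8$-element dihedral group $\mathbf D_4$. Barto, Hadek, and Zhuk~\cite{BHZ} characterized higher levels of relaxations by minions, and the levels of the $\Z_p$ relaxation by systems of vectors. They deduced that the second level of the $\Z_2$ relaxation solves $\mathbf D_4$, and that the $p$-th level of the $\Z_p$ relaxation solves $\Z_{p^2}$. They left $\Z_8$ and $\mathbf D_8$ as test cases, and named the passage from seven elements to arbitrary finite domains as a broader goal. This paper settles both the test cases and the general case.

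\subsection{Singleton levels}

We work with the levels defined in~\cite{BHZ}. Call the variables and the constraints of an instance its \emph{items}. The $k$-th level of the $\Z_p$ relaxation asks for weights in $\Z_p$ on the joint values of every $k$ items. The weights must sum to $1$ and have consistent marginals, so this is a system of linear equations. The singleton version tests whether a given joint value can carry all the weight, deletes it if it cannot, and repeats.

Our main result, Theorem~\ref{thm:main}, concerns instances with a WNU polymorphism and domains of size at most $N$. It says that the singleton version, run on level $N^5$ with all primes $p\le N$, decides these instances correctly. The level does not depend on the arities of the constraints, and the algorithm never uses the polymorphism. It follows that cohomological $rN^5$-consistency solves every tractable template with $N$ elements and arity at most $r$ (Corollary~\ref{cor:cohom}).

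\subsection{Solving the octagon}

The group $\Z_8$ shows why higher levels help. Some linear combination of an unsolvable system modulo $8$ reads $0=4$. This gives, for each equation $C$, a nonnegative integer function $g_C$ of its variables that is divisible by $8$ when $C$ holds, such that $\sum_C g_C\equiv4\pmod 8$ for all assignments. Thus $\binom{\sum_C g_C}{4}$ is always odd. By Vandermonde's identity it is a sum of products, each of which involves at most four equations and is even when they hold. So the fourth level of the $\Z_2$ relaxation refutes the system. Beame and Riis~\cite{BR} used binomial coefficients in this way for the pigeonhole principle. Proposition~\ref{prop:cyclic} treats all prime powers, and Proposition~\ref{prop:lower} gives the matching lower bound for $p^2$.

For the full symmetry group $\mathbf D_8$ of the octagon there is no such linear combination. We instead show that coset constraints with an empty intersection have a Nullstellensatz refutation of bounded degree. The argument works for every Mal'tsev operation that is triangular in suitable coordinates over $\Z_p$, which is a form of nilpotence. This is our second main result, Theorem~\ref{thm:triangular}.

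\subsection{From WNU operations to triangular operations}

Suppose that the algorithm accepts an unsolvable instance. By induction, it is correct on smaller domains. This makes the instance consistent enough for a theorem of Zhuk~\cite{Zhuk24}, which produces a related instance whose domains all contain a layer that behaves like $\Z_p$, for one prime $p$.

We factor out this layer, solve the quotient by induction, and use its solutions to build a retraction of the instance. Retractions preserve acceptance by the algorithm. The domains that cannot be shrunk in this way turn out to be triangular, so the induction ends at Theorem~\ref{thm:triangular}.

\subsection{Results, borrowed ideas, and directions}

The one deep result that we use without proof is Zhuk's theorem on crucial instances, stated as Theorem~\ref{thm:zhuk}. In particular, we do not give an independent proof of the dichotomy theorem.

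Several other ideas are borrowed. Shrinking an instance by polynomial retractions is due to Mar\'oti~\cite{Mar}. Obtaining them from solutions of a quotient by central congruences is a step of Bulatov's algorithm~\cite{Bul}, and retracts also appear in~\cite{Zhuk25}. Lemma~\ref{lem:canc} is a variant of the description of E-minimal algebras in~\cite[Chapter~13]{HM}. Low-degree representations of nilpotent operations are known from~\cite{BST,Aic}, and the layer-by-layer construction in Lemma~\ref{lem:sift} follows the usual way of generating Mal'tsev relations~\cite{BD}. The new steps are the degree bound for intersections (Proposition~\ref{prop:ideal}) and the reduction of correctness of the relaxation to the triangular case.

The exponent in the running time depends on $N$. For our algorithm this is unavoidable, since a level of order $\sqrt N$ is necessary (Proposition~\ref{prop:grow}). We do not know whether the level must grow with $N$ when the equations are solved over $\Z$, and we do not obtain one polynomial time bound for all domain sizes.

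\section{Preliminaries}

We follow the Label Cover formalism of~\cite{BHZ}.

\begin{defin}
A \emph{CSP instance} $\I$ has finitely many variables $x$ with nonempty finite domains $D_x$, and finitely many constraints. A constraint $C$ has a nonempty set of variables $\Var(C)$, its \emph{scope}, and is identified with a subset of $\prod_{x\in\Var(C)}D_x$. The instance is \emph{1-consistent} if every constraint projects onto $D_x$ for each $x$ in its scope.

A \emph{polymorphism} of $\I$ is a family of operations of the same arity, one on each domain, which preserves every constraint when applied coordinatewise. We denote all its members by the same letter.
\end{defin}

A constraint that is written with a repeated variable is always first rewritten in this form. An operation $w$ of arity at least two is a \emph{WNU} if $w(b,a,\dots,a)=w(a,b,a,\dots,a)=\dots=w(a,\dots,a,b)$, and it is \emph{idempotent} if $w(a,\dots,a)=a$. An operation $m$ is \emph{Mal'tsev} if $m(a,b,b)=m(b,b,a)=a$. A \emph{retraction} is a self-map $g$ with $g\circ g=g$. If $g$ is any self-map of a set with at most $N$ elements, then $g^{N!}$ is a retraction.

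\begin{defin}
An \emph{LC instance} $\D$ has finitely many variables $x$ with finite domains $D_x$, and finitely many constraints $x=\alpha(y)$ with $\alpha\colon D_y\to D_x$. We always regard the constraints $x=\id(x)$ as present. A \emph{point} is a pair $(x,a)$ with $a\in D_x$.

A \emph{$\cZ_q$-solution} of $\D$ is a family of functions $f_x\colon D_x\to\Z_q$, each with sum $1$, such that $f_x=\alpha^+(f_y)$ for every constraint $x=\alpha(y)$. Here $\alpha^+(f)(a)=\sum_{\alpha(b)=a}f(b)$.

The variables of the LC instance $\lc(\I)$ are the \emph{items} of $\I$, that is, its variables and its constraints. The domain of a constraint $C$ is the set $C$. For each $x\in\Var(C)$ there is the LC constraint $x=\pi_x(C)$, where $\pi_x$ is the projection.
\end{defin}

\begin{defin}[Saturated power \cite{BHZ}]
The variables of $\pow_k\D$ are the $k$-tuples $\bar x$ of variables of $\D$, with domains $D_{x_1}\times\dots\times D_{x_k}$. Its constraints are
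\begin{enumerate}
\item[(1)] $\bar x=(\alpha_1\times\dots\times\alpha_k)(\bar y)$, whenever each $x_i=\alpha_i(y_i)$ is a constraint of $\D$;
\item[(2)] $\bar x\circ\sigma=\sigma^*(\bar x)$ for all $\bar x$ and $\sigma\colon[k]\to[k]$, where $\sigma^*(\bar d)=\bar d\circ\sigma$.
\end{enumerate}
The \emph{$k$-th level of the $\Z_p$ relaxation} accepts $\I$ if $\pow_k\lc(\I)$ has a $\cZ_p$-solution.
\end{defin}

We will use such solutions as linear functionals.

\begin{lem}\label{lem:E}
Suppose that $\pow_k\D$ has a $\cZ_p$-solution. Consider the space of $\Z_p$-valued functions of $s\in\prod_xD_x$ spanned by the products $\phi_1(s_{x_1})\cdots\phi_k(s_{x_k})$. There is a linear functional $E$ on this space with $E(1)=1$ and the following property. For every constraint $x=\alpha(y)$, replacing a factor $\phi(s_x)$ of such a product by $\phi(\alpha(s_y))$ does not change the value of $E$.
\end{lem}

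\begin{proof}
Let $f$ be the solution, and let $U$ be the set of entries of a tuple $\bar x$. Apply (2) to the map $\sigma$ that sends each position to the first position holding the same variable. It shows that $f_{\bar x}$ is supported on tuples that give equal values to equal variables. Summation against $f_{\bar x}$ thus defines a functional $E_{\bar x}$ on the functions that depend only on $U$. If all entries of $\bar y$ lie in $U$, then $\bar y=\bar x\circ\sigma$ for some $\sigma$, so $E_{\bar x}$ extends $E_{\bar y}$.

Fix $o\in\prod_xD_x$. The products of indicators $\prod_{x\in V}[s_x=a_x]$ with all $a_x\ne o_x$ form a basis of the space of all functions. Those with $V\subseteq U$ span the functions that depend only on $U$. On each basis element with $|V|\le k$, all the functionals $E_{\bar x}$ with $V\subseteq U$ agree, and for $V=\emptyset$ they give $1$. Hence they have a common extension $E$. The replacement property is a constraint of type (1).
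\end{proof}

\section{Singleton levels}

\subsection{The algorithm}

Fix an integer $N\ge2$. We write $\delta_a$ for the indicator function of $a$.

\begin{defin}
A \emph{singleton family} of an LC instance consists of nonempty sets $H_x\subseteq D_x$ with the following property. For every $x$, every $a\in H_x$, and every prime $p\le N$, there is a $\cZ_p$-solution $f$ such that $f_x=\delta_a$ and each $f_y$ is supported in $H_y$. A CSP instance $\I$ \emph{passes level $k$} if $\pow_k\lc(\I)$ has a singleton family.
\end{defin}

A union of singleton families is a singleton family, so if there is one, there is a largest one. To compute it, start with the full domains and keep deleting points that violate the definition. Each test is a Gaussian elimination. For fixed $k$ and $N$ this takes polynomial time, with constraints given as lists of tuples.

\begin{thm}\label{thm:main}
Let $\I$ be a CSP instance that has an idempotent WNU polymorphism and whose domains have at most $N$ elements. Let $k\ge N^5$. Then
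$$\I\text{ passes level }k\iff\I\text{ has a solution}.$$
\end{thm}

A solution gives a singleton family of one-element sets. The other implication is proved in Section~\ref{sec:proof}.

\subsection{Images and reductions}

We need to know which changes to an instance preserve acceptance.

\begin{defin}\label{def:image}
A CSP instance $\I'$ with domains $D'_x$ is an \emph{image} of $\I$ if there are a map $S$ from the variables of $\I'$ to those of $\I$, and surjections $\beta_x\colon D_{S(x)}\to D'_x$, such that every constraint $C'$ of $\I'$ satisfies one of the following.
\begin{enumerate}
\item[(i)] For some constraint $C$ of $\I$ we have $S(\Var(C'))\subseteq\Var(C)$, and $(\beta_x(a_{S(x)}))_{x\in\Var(C')}\in C'$ for all $a\in C$.
\item[(ii)] $S$ has a constant value $z$ on $\Var(C')$, and $(\beta_x(a))_{x\in\Var(C')}\in C'$ for all $a\in D_z$.
\end{enumerate}
\end{defin}

Examples are dropping, enlarging, or projecting constraints, and taking quotients or retracts.

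Given a polymorphism $w$, a \emph{reduction} of $\I$ is obtained by replacing each domain with a nonempty subset closed under $w$ and restricting the constraints. For a singleton family $H$ of $\pow_k\lc(\I)$ and an item $y$, let $H_y$ be the set of first entries of the tuples in $H_{y\dots y}$. We call $\I$ \emph{$k$-tight} if it has such a family with $H_x=D_x$ for all variables $x$ of $\I$.

\begin{lem}\label{lem:closure}
Let $\I$ be an instance with an idempotent polymorphism $w$.
\begin{enumerate}
\item[(a)] If $\I$ passes level $k$, so does every image of $\I$. If $\I$ is $k$-tight, so is every image of $\I$.
\item[(b)] If $\I$ is $k$-tight, then it is 1-consistent.
\item[(c)] If $\I$ passes level $k$, then it has a $k$-tight reduction.
\item[(d)] If $\I$ is $k$-tight, $k\ge2$, and $a\in D_x$, then $\I$ has a $(k-1)$-tight reduction in which the domain of $x$ is $\{a\}$.
\end{enumerate}
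Parts (a) and (b) do not use $w$.
\end{lem}

\begin{proof}
(a) Extend $S$ and $\beta$ to constraints. Let $S(C')$ be $C$ in case (i) and $z$ in case (ii), and let $\beta_{C'}$ be the map into $C'$ written there. Extend both coordinatewise to tuples of items. For each constraint $\bar x=\gamma'(\bar y)$ of $\pow_k\lc(\I')$ there is then a constraint $S(\bar x)=\gamma(S(\bar y))$ of $\pow_k\lc(\I)$ with $\beta_{\bar x}\circ\gamma=\gamma'\circ\beta_{\bar y}$. So a $\cZ_p$-solution $f$ yields the $\cZ_p$-solution $(\beta_{\bar x}^+(f_{S(\bar x)}))_{\bar x}$, and a singleton family $H$ yields the singleton family $(\beta_{\bar x}(H_{S(\bar x)}))_{\bar x}$. Tightness is preserved because the maps $\beta_x$ are onto.

(b) Let $H$ be any singleton family and $\bar x=\gamma(\bar y)$ a constraint. A solution with $f_{\bar y}=\delta_b$ has $f_{\bar x}=\delta_{\gamma(b)}$, and a solution with $f_{\bar x}=\delta_a$ has $f_{\bar y}$ nonzero somewhere on $\gamma^{-1}(a)$. Hence $\gamma(H_{\bar y})=H_{\bar x}$. Taking $\gamma=\sigma^*$ with $\sigma$ constant, and then $\gamma=\pi_x\times\dots\times\pi_x$, we get
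\begin{equation}\label{eq:ac}
\pr_jH_{\bar y}=H_{y_j},\qquad \pi_x(H_C)=H_x.
\end{equation}
We also see that $H_{y\dots y}$ consists of constant tuples. The second equality gives (b).

(c) Let $H$ be the largest singleton family and $n$ the arity of $w$. The constraint maps of the power commute with $w$. So if $f^1,\dots,f^n$ are $\cZ_p$-solutions, then so is
$$f_{\bar y}(b)=\sum_{w(b_1,\dots,b_n)=b}f^1_{\bar y}(b_1)\cdots f^n_{\bar y}(b_n).$$
If $f^j_{\bar x}=\delta_{a_j}$ for all $j$, then $f_{\bar x}=\delta_{w(a_1,\dots,a_n)}$. Therefore the sets $w(H_{\bar y},\dots,H_{\bar y})$ form a singleton family. By maximality, each $H_{\bar y}$, and hence each $H_x$, is closed under $w$. By \eqref{eq:ac}, $H$ is also a singleton family for the reduction to the sets $H_x$, and this reduction is $k$-tight.

(d) Let $H$ witness tightness. For tuples $\bar y$ of $k-1$ items put $H'_{\bar y}=\{\bar d:(a,\bar d)\in H_{x\bar y}\}$. These sets are nonempty by \eqref{eq:ac}. Given $\bar d\in H'_{\bar y}$ and a prime $p\le N$, take a $\cZ_p$-solution $f$ supported in $H$ with $f_{x\bar y}=\delta_{(a,\bar d)}$, and put $f'_{\bar z}=f_{x\bar z}(a,\cdot)$.

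The sum of $f'_{\bar z}$ equals $f_{x\dots x}(a,\dots,a)$ for every $\bar z$, and the choice $\bar z=\bar y$ shows that it is $1$. If $\gamma$ is a constraint map on level $k-1$, then $\id\times\gamma$ is one on level $k$. So $f'$ is a $\cZ_p$-solution supported in $H'$, with $f'_{\bar y}=\delta_{\bar d}$. Thus $H'$ is a singleton family, and $H'_x=\{a\}$. By \eqref{eq:ac}, the instance obtained by reducing $D_x$ to $\{a\}$ passes level $k-1$. Now apply (c).
\end{proof}

\section{The $\Z_p$ relaxation}

In this section $p$ is a fixed prime, and no singleton tests are used.

\subsection{Triangular operations}

\begin{defin}
A Mal'tsev operation $m$ on a set $A$ is \emph{$p$-triangular} if $A$ can be identified with some $\Z_p^h$, $h\ge0$, so that
$$m(a,b,c)_i=a_i-b_i+c_i+g_i(a_{<i},b_{<i},c_{<i})\qquad(1\le i\le h)$$
for some functions $g_i$. Here $a_{<i}=(a_1,\dots,a_{i-1})$.
\end{defin}

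\begin{lem}\label{lem:ext}
Let $m$ be a Mal'tsev operation on $A$. Let $\tau$ be a permutation of $A$ whose orbits all have size $p$, such that $m(\tau^ia,\tau^jb,\tau^lc)=\tau^{i-j+l}m(a,b,c)$ holds identically. If the operation induced on the orbits is $p$-triangular, then so is $m$.
\end{lem}

\begin{proof}
Choose a representative $a$ of each orbit. Give $\tau^ia$ the coordinates of its orbit, followed by the new coordinate $i$.
\end{proof}

For example, $ab^{-1}c$ is $p$-triangular on every finite $p$-group: use induction, with $\tau$ the multiplication by a central element of order $p$. This operation preserves all cosets of subgroups of powers of the group. So the next theorem covers coset constraints over every group of order $p^h$.

\begin{thm}\label{thm:triangular}
Let $h\ge1$. Let $\I$ be an instance whose domains have at most $p^h$ elements, with a polymorphism $m$ that is $p$-triangular on every domain. If $k\ge hp^{4h-3}$ and $\pow_k\lc(\I)$ has a $\cZ_p$-solution, then $\I$ has a solution.
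\end{thm}

We first fix some notation. Let $\Omega=\prod_xD_x$ be the set of all assignments. The \emph{$i$-th layer} $u_i$ of $u\in\Omega$ is the vector of the $i$-th coordinates of all those variables that have one. It ranges over a vector space $L_i$. Comparing $m(a,b,c)$ with $m(a,b,b)=a$, we get
\begin{equation}\label{eq:shift}
b_{<i}=c_{<i}\quad\Longrightarrow\quad m(a,b,c)_{<i}=a_{<i}\ \text{ and }\ m(a,b,c)_i=a_i-b_i+c_i.
\end{equation}

Give each coordinate in layer $i$ the weight $\omega_i=p^{2i-2}$, and put $\omega=\omega_h$. The \emph{degree} of a $\Z_p$-valued function is the least weighted degree of a polynomial that represents it. For $R\subseteq\Omega$, let $I_d(R)$ be the space of functions of degree at most $d$ that vanish on $R$.

A map $\Phi$ from a space with weighted coordinates to $\Omega$ is \emph{$c$-bounded} if, for each $i$, its coordinates in layer $i$ have degree at most $c\omega_i$. In that case $\deg(f\circ\Phi)\le c\deg f$. Each function $g_i$ has degree at most
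$$3(p-1)(\omega_1+\dots+\omega_{i-1})=\tfrac{3}{p+1}(\omega_i-1)\le\omega_i.$$
Hence, if $\Phi,\Phi',\Phi''$ are $c$-bounded, then so is $m(\Phi,\Phi',\Phi'')$.

For a nonempty $R\subseteq\Omega$ closed under $m$, let $R^{[i]}$ be the set of assignments that agree with some member of $R$ on the first $i$ layers. It is closed under $m$, and $R^{[0]}=\Omega$, $R^{[h]}=R$.

\begin{lem}\label{lem:sift}
Let $R\subseteq\Omega$ be nonempty and closed under $m$.
\begin{enumerate}
\item[(a)] For every $i\in[h]$ there are a subspace $W_i\le L_i$ and a map $s_i\colon\Omega\to L_i$, depending only on $u_{<i}$ and with coordinates of degree at most $\omega_i$, such that
$$R^{[i]}=\{u\in R^{[i-1]}:u_i-s_i(u)\in W_i\}.$$
\item[(b)] Every $f\in I_d(R)$ is a sum of products $gg'$ with $g\in I_\omega(R)$ and $\deg g'\le d$.
\end{enumerate}
\end{lem}

\begin{proof}
For $u\in R$ consider the set $\{v_i-u_i:v\in R,\ v_{<i}=u_{<i}\}$. It does not depend on $u$: by \eqref{eq:shift}, if $v$ realizes a difference at $u$, then $m(u',u,v)$ realizes it at $u'\in R$. It is therefore closed under addition, and so it is a subspace $W_i$.

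We construct 1-bounded maps $\Phi_i\colon\Omega\to R$, depending only on the first $i$ layers, such that $\Phi_i(u)$ agrees with $u$ on these layers whenever $u\in R^{[i]}$. Fix $o\in R$ and let $\Phi_0$ be constantly $o$. Given $\Phi_{i-1}$, put $s_i(u)=\Phi_{i-1}(u)_i$. Then (a) holds for $i$ by the definition of $W_i$.

Choose a basis $b_1,\dots,b_r$ of $W_i$, and extend the dual basis to linear forms $\lambda_1,\dots,\lambda_r$ on $L_i$. For $t\in\Z_p$ choose $\gamma_\nu(t)\in R$ that agrees with $o$ below layer $i$ and has $i$-th layer $o_i+tb_\nu$. The map
$$\Gamma_\nu(u)=\gamma_\nu\bigl(\lambda_\nu(u_i-s_i(u))\bigr)$$
is 1-bounded. Indeed, its lower layers are constant, its $i$-th layer has degree at most $\omega_i$, and its higher layers have degree at most $(p-1)\omega_i$. Start with $\Phi=\Phi_{i-1}$ and replace $\Phi$ by $m(\Phi,o,\Gamma_\nu)$ for $\nu=1,\dots,r$. For $u\in R^{[i]}$, by \eqref{eq:shift}, this leaves the lower layers unchanged and adds $u_i-s_i(u)$ to the $i$-th layer. So the result can serve as $\Phi_i$.

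For (b), note that $\Phi=\Phi_h$ is a 1-bounded retraction onto $R$. Hence $f=f-f\circ\Phi$, and $z-z\circ\Phi\in I_\omega(R)$ for every coordinate function $z$. Write $f$ as a combination of monomials $z_1\cdots z_l$ of degree at most $d$, and use
$$z_1\cdots z_l-(z_1\cdots z_l)\circ\Phi=\sum_{j=1}^l(z_j-z_j\circ\Phi)\prod_{j'<j}(z_{j'}\circ\Phi)\prod_{j'>j}z_{j'}.\qedhere$$
\end{proof}

The bound in the next proposition depends neither on the number of variables nor on the number of sets.

\begin{prop}\label{prop:ideal}
Let $R_1,\dots,R_l\subseteq\Omega$ be nonempty and closed under $m$. Put $J_d=\sum_jI_d(R_j)$ and $\Delta=p\omega^2=p^{4h-3}$. Then, for every $d\ge0$,
$$I_d(R_1\cap\dots\cap R_l)\subseteq J_{d+h\Delta}.$$
\end{prop}

\begin{proof}
Multiplication by a function of degree at most $d'$ maps $J_d$ into $J_{d+d'}$. Put $S_i=\bigcap_jR_j^{[i]}$. We prove by induction on $i$ that $I_d(S_i)\subseteq J_{d+i\Delta}$ for all $d$. This is clear for $i=0$. Let $i\ge1$. We may assume $S_{i-1}\ne\emptyset$, since otherwise $S_i=S_{i-1}$.

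Let $W^j$ and $s^j$ be given by Lemma~\ref{lem:sift}(a) for $R_j$ and layer $i$. Define
$$e\colon\Omega\to Q=\prod_jL_i/W^j,\qquad e(u)=\bigl(u_i-s^j(u)+W^j\bigr)_j.$$
Then $S_i=\{u\in S_{i-1}:e(u)=0\}$. The $j$-th component of $e$ vanishes on $R_j$, so
\begin{equation}\label{eq:forms}
\lambda\circ e\in J_\omega\quad\text{for every linear form }\lambda\text{ on }Q.
\end{equation}
We claim that
\begin{equation}\label{eq:hom}
e(m(a,b,c))=e(a)-e(b)+e(c)\qquad\text{for }a,b,c\in S_{i-1}.
\end{equation}
Fix $j$. Obtain $a'$ from $a$ by changing its $i$-th layer to $s^j(a)$, and define $b',c'$ likewise. These assignments lie in $R_j^{[i]}$, so $m(a',b',c')$ does too, and the $j$-th component of $e$ vanishes on it. The assignment $m(a,b,c)$ agrees with $m(a',b',c')$ below layer $i$, and their difference in layer $i$ is $(a_i-a'_i)-(b_i-b'_i)+(c_i-c'_i)$. This proves \eqref{eq:hom}. In particular, $T=e(S_{i-1})$ is an affine subspace of $Q$.

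\emph{Case 1: $0\notin T$.} Some linear form $\lambda$ is constantly $1$ on $T$. By \eqref{eq:forms} and induction,
$$1=\lambda\circ e+(1-\lambda\circ e)\in J_\omega+I_\omega(S_{i-1})\subseteq J_{i\Delta}.$$
So $J_{d+i\Delta}$ contains every function of degree at most $d$.

\emph{Case 2: $0\in T$.} Fix $o\in S_i$. Choose a basis $b_1,\dots,b_r$ of $T$, and extend the dual basis to linear forms $\lambda_1,\dots,\lambda_r$ on $Q$. Choose maps $\gamma_\nu\colon\Z_p\to S_{i-1}$ with $\gamma_\nu(0)=o$ and $e(\gamma_\nu(t))=-tb_\nu$. Introduce new coordinates $t=(t_1,\dots,t_r)$, each of weight $\omega$, and put
$$\Psi_0(u,t)=u,\qquad\Psi_\nu(u,t)=m\bigl(\Psi_{\nu-1}(u,t),o,\gamma_\nu(t_\nu)\bigr).$$
Every function of $t_\nu$ has degree at most $(p-1)\omega$, so $\Psi=\Psi_r$ is $p\omega$-bounded. Also $\Psi(u,0)=u$. Write $t(u)=(\lambda_\nu(e(u)))_\nu$. By \eqref{eq:hom}, $\Psi(u,t(u))\in S_i$ for all $u\in S_{i-1}$.

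Let $f\in I_\omega(S_i)$. The function $f\circ\Psi$ has degree at most $\Delta$. Separating the monomials that contain some $t_\nu$, we get
$$f(\Psi(u,t))=f(u)+\sum_\nu t_\nu F_\nu(u,t),\qquad\deg F_\nu\le\Delta-\omega.$$
Substitute $t=t(u)$, which does not increase degrees. The left side then belongs to $I_\Delta(S_{i-1})\subseteq J_{i\Delta}$. The sum on the right belongs to $J_\Delta$ by \eqref{eq:forms}. Hence $I_\omega(S_i)\subseteq J_{i\Delta}$, and Lemma~\ref{lem:sift}(b), applied to $S_i$, gives $I_d(S_i)\subseteq J_{d+i\Delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangular}]
For a constraint $C$, let $R_C\subseteq\Omega$ be the set of assignments that satisfy it. It is nonempty, since a $\cZ_p$-solution exists. Suppose that $\I$ has no solution. Proposition~\ref{prop:ideal} with $d=0$ gives $1=\sum_Cf_C$ with $f_C\in I_k(R_C)$.

Take $E$ from Lemma~\ref{lem:E} for $\D=\lc(\I)$. All weights are at least $1$, so $f_C$ is a combination of products of at most $k$ functions of single variables. In each product, replace $s_x$ by $\pi_x(s_C)$ for all $x\in\Var(C)$. This does not change the value of $E$. The resulting function evaluates $f_C$ at a member of $R_C$, so it is zero. Thus $E(f_C)=0$ for all $C$, which contradicts $E(1)=1$.
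\end{proof}

\subsection{Linear equations modulo prime powers}

For cyclic groups a much lower level suffices. If $\I$ is a linear system over $\Z_q$, then a $\cZ_q$-solution $f$ of $\lc(\I)$ gives the solution $x\mapsto\sum_af_x(a)a$. So the next proposition shows that level $p^{\ell-1}$ solves linear equations modulo $p^\ell$.

\begin{prop}\label{prop:cyclic}
Let $\ell\ge1$ and $k=p^{\ell-1}$. If $\pow_k\D$ has a $\cZ_p$-solution, then $\D$ has a $\cZ_{p^\ell}$-solution.
\end{prop}

\begin{proof}
Suppose not. By the Smith normal form, some combination of the linear equations that define a $\cZ_{p^\ell}$-solution has zero left side and nonzero right side. After scaling, the right side is $k$. Evaluate the left side at $f_x=\delta_{s_x}$. We obtain functions $g_c\colon D_x\to\Z_{p^\ell}$, one for each constraint $c$ of the form $x=\alpha(y)$, such that
$$\sum_c\bigl(g_c(s_x)-g_c(\alpha(s_y))\bigr)=k\qquad\text{for all }s.$$
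In the ring $\Z_p[T]/(T^{k+1})$ we have $(1+T)^k=1+T^k$ and $(1+T)^{p^\ell}=1$. Hence
$$\prod_c(1+T)^{g_c(s_x)}(1+T)^{-g_c(\alpha(s_y))}=1+T^k.$$
Each factor has constant term $1$. So the coefficient of $T^k$ on the left is a sum of products of at most $k$ functions of single variables, and $E$ maps it to $1$. By Lemma~\ref{lem:E}, replacing every $g_c(s_x)$ by $g_c(\alpha(s_y))$ does not change this value. But the product then becomes $1$, and the coefficient becomes $0$.
\end{proof}

\begin{prop}\label{prop:lower}
Some unsolvable linear system over $\Z_{p^2}$ is accepted by every level $k\le p-1$ of the $\Z_p$ relaxation.
\end{prop}

\begin{proof}
We use a pigeonhole system. Its variables are the cells of a $(2p-1)\times(3p-1)$ array, and every \emph{line} (row or column) must sum to $1$. It is unsolvable because $2p-1\not\equiv3p-1\pmod{p^2}$.

Take an indeterminate $z_c$ for each cell $c$. We define a linear functional $E$ on the polynomials over $\Z_p$ of ordinary degree at most $p-1$. Let $M$ be the set of cells that occur in a monomial. The monomial has value $(-1)^{|M|}/|M|!$ if no two cells of $M$ share a line, and value $0$ otherwise. Within the degree bound, $E$ vanishes on all multiples of
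\begin{equation}\label{eq:php}
z_c^2-z_c,\qquad z_cz_{c'}\ \ (c\ne c'\text{ on a common line}),\qquad 1-\sum_{c\in L}z_c\ \ (L\text{ a line}).
\end{equation}
Only the last case needs checking, and only for a monomial in which no two cells share a line. If $M$ meets $L$, exactly one term of the sum survives, and it leaves $M$ unchanged. Otherwise the number of surviving terms is $-(|M|+1)$ modulo $p$, and each has value $(-1)^{|M|+1}/(|M|+1)!$.

Attach a polynomial $P_{y,d}$ to each point of the LC instance. For a cell $c$, put $P_{c,1}=z_c$ and $P_{c,0}=1-z_c$. For a line $L$ and the tuple $d$ with $1$ at $c$ and $0$ elsewhere, put $P_{L,d}=z_c$. All other points get $0$. Define
$$f_{\bar y}(\bar d)=E(P_{y_1,d_1}\cdots P_{y_k,d_k}).$$
Each of the following polynomials is, up to sign, either zero or one of \eqref{eq:php}:
$$\sum_dP_{y,d}-1,\qquad P_{y,d}P_{y,d'}-[d=d']P_{y,d},\qquad P_{c,a}-\sum_{d:\,d_c=a}P_{L,d}\ \ (c\in L).$$
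The first lets us sum out positions, and shows that $f_{\bar y}$ has sum $1$. The second lets us repeat positions. Together they give the constraints of type (2). The third gives those of type (1).
\end{proof}

Thus $p$ is the least level that solves linear equations modulo $p^2$, as conjectured in~\cite{BHZ}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

An idempotent WNU $w$ is \emph{special} if each map $g_a(u)=w(a,\dots,a,u)$ is a retraction. For $n\ge3$, let $\W_n$ be the class of finite algebras whose only basic operation is an $n$-ary special WNU. An instance is \emph{over $\W_n$} if its domains are such algebras and their operations form a polymorphism. For a prime $p\mid n-1$, the algebra $\mathbf Z_p\in\W_n$ is $\Z_p$ with the operation $u_1+\dots+u_n$.

Any idempotent WNU polymorphism $w$ on domains of size at most $N$ can be made special in a standard way~\cite{MM}. Put $w_1=w$ and $w_{j+1}=w(w_j,\dots,w_j)$, with disjoint blocks of variables. If one argument of $w_j$ is $b$ and all others are $a$, its value is $g_a^j(b)$. So $\hat w=w_{N!}$ is a special WNU. Each variable occurs exactly once in the term for $\hat w$.

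\subsection{Cancellative algebras}

In this section, a \emph{polynomial} of $A\in\W_n$ is a map $u\mapsto t(u,b_1,\dots,b_l)$, where $t$ is a term and $b_j\in A$. The number of occurrences of $u$ in $t$ is a \emph{coefficient} of the polynomial; one map can have several coefficients. Coefficients multiply under composition and add under $w$.

\begin{defin}
Let $p\mid n-1$ be a prime. An algebra $A\in\W_n$ is \emph{$p$-cancellative} if every polynomial with a coefficient congruent to $1$ modulo $p$ is a permutation. It is \emph{cancellative} if this holds for some prime $p\mid n-1$.
\end{defin}

One-element algebras are $p$-cancellative. So are subalgebras and quotients of $p$-cancellative algebras, since they inherit injectivity and surjectivity, respectively. The property also survives the passage from $w$ to $\hat w$: expanding $\hat w$ does not change the numbers of occurrences, and $n-1$ divides $n^{N!}-1$.

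\begin{lem}\label{lem:canc}
Let $A$ be $p$-cancellative, and put $m(a,b,c)=w(a,b,\dots,b,c)$.
\begin{enumerate}
\item[(a)] The operation $m$ is Mal'tsev.
\item[(b)] A polynomial with a coefficient divisible by $p$ has at most one fixed point. A polynomial that is a retraction is constant or the identity.
\item[(c)] The operation $m$ is $p$-triangular.
\end{enumerate}
\end{lem}

\begin{proof}
We compute coefficients modulo $p$. The three arguments of $m$ have coefficients $1,-1,1$.

(a) The map $g_b$ is both a retraction and a permutation, so it is the identity. Now use the WNU identities.

(b) Let $g$ have coefficient $0$, and fix $c\in A$. Then $u\mapsto m(u,g(u),c)$ is a permutation that sends every fixed point of $g$ to $c$. This proves the first claim. A polynomial retraction equals its own $(p-1)$-th power, which has coefficient $0$ or $1$. It is constant in the first case and the identity in the second.

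(c) We use induction on $|A|$, the case $|A|=1$ being trivial. Choose $a\ne b$ that generate a minimal nonzero congruence. Reflexive subalgebras of $A^2$ are congruences by (a). Hence the congruence generated by a pair consists of the images of this pair under polynomials.

Every polynomial $g$ with coefficient $0$ satisfies $g(a)=g(b)$. Otherwise, by minimality, some polynomial $g'$ maps $(g(a),g(b))$ to $(a,b)$, and $g'\circ g$ contradicts (b). It follows that
\begin{equation}\label{eq:agree}
\text{polynomials with the same coefficient that agree at $a$ also agree at $b$.}
\end{equation}
Indeed, for such $g,g'$ the polynomial $m(g(u),g'(u),a)$ has coefficient $0$. So $m(g(b),g'(b),a)=a=m(g'(b),g'(b),a)$, and $m$ is injective in its first argument.

Put $\tau_y(u)=m(u,a,y)$ and $\tau=\tau_b$. Then $\tau$ is a permutation and $\tau_a=\id$. As $y\mapsto\tau_y(u)$ is injective, $\tau$ has no fixed point. The polynomial $y\mapsto\tau_y^p(u)$ has coefficient $0$, so $\tau^p=\id$. Thus all orbits of $\tau$ have size $p$. Applying \eqref{eq:agree} to polynomials in $y$, we get in every position
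$$w(u_1,\dots,\tau(u_j),\dots,u_n)=\tau(w(u_1,\dots,u_n)).$$
So the orbits form a congruence, and the identity in Lemma~\ref{lem:ext} holds. That lemma and the induction hypothesis for the quotient finish the proof.
\end{proof}

\begin{lem}\label{lem:base}
Let $\I$ be an instance over $\W_n$ whose domains are cancellative and have at most $N$ elements. If $\I$ passes a level $k\ge N^5/16$, then it has a solution.
\end{lem}

\begin{proof}
All constraints are nonempty, since $\I$ passes. Partition the variables into sets $X_p$, indexed by the primes $p\mid n-1$, so that the domains in $X_p$ are $p$-cancellative. Let $\I_p$ have the variables $X_p$ and the projections to $X_p$ of the constraints that meet $X_p$. It passes level $k$ by Lemma~\ref{lem:closure}(a).

If all domains of $\I_p$ have one element, then $\I_p$ has a solution. Otherwise, by Lemma~\ref{lem:canc}(c), its largest domain has size $p^h\le N$ with $h\ge1$. Then $p\le N$ and $hp^{4h-3}\le(N/2)(N^4/8)\le k$, so $\I_p$ has a solution by Theorem~\ref{thm:triangular}.

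It remains to show that these solutions together solve $\I$. Fix $p$, and choose $1\le c\le n-1$ that is $1$ modulo $p$ and $0$ modulo the other prime divisors of $n-1$. Let $t_p(u,v)$ be the $N!$-fold iterate, in $u$, of the term $w(u,\dots,u,v,\dots,v)$ with $c$ copies of $u$. As a map of $u$, it is a retraction with coefficient $c^{N!}$, and it fixes $v$. So $t_p(u,v)=u$ on the domains in $X_p$, and $t_p(u,v)=v$ on all other domains by Lemma~\ref{lem:canc}(b). The terms $t_p$ preserve every constraint, so every constraint is the product of its projections to the sets $X_p$.
\end{proof}

\subsection{Crucial instances}

We recall some notions from~\cite{Zhuk24}. All instances here are over $\W_n$, and variables that occur in no constraint are discarded.

A 1-consistent instance is \emph{cycle-consistent} if the following holds for every sequence $x_0,C_1,x_1,\dots,C_l,x_l=x_0$ with $x_{j-1},x_j\in\Var(C_j)$ and every $a\in D_{x_0}$. There are values $a=a_0,a_1,\dots,a_l=a$ such that each $(a_{j-1},a_j)$ lies in the projection of $C_j$ to $(x_{j-1},x_j)$.

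An instance is \emph{fragmented} if its variables can be split into two nonempty parts with every scope inside one part. Its \emph{point graph} has the vertices $(x,a)$ with $a\in D_x$, and two vertices are adjacent if they occur together in a tuple of a constraint. A 1-consistent instance that is not fragmented is \emph{linked} if this graph is connected. The solution set is \emph{subdirect} if every vertex occurs in a solution. A 1-consistent instance is \emph{irreducible} if every instance that consists of projections of its constraints, and is neither fragmented nor linked, has a subdirect solution set.

A constraint $C'$ is \emph{weaker} than $C$ if $\Var(C')\subseteq\Var(C)$ and $C$ implies $C'$, but not conversely. An unsolvable instance is \emph{crucial} if every constraint depends on all its variables, and replacing any one constraint by all weaker constraints preserved by $w$ makes the instance solvable. Every unsolvable 1-consistent instance can be made crucial: drop inessential variables and trivial constraints, and perform such replacements for as long as the instance stays unsolvable. The result is an image of the original instance.

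An \emph{expanded covering} of $\I$ is an instance over $\W_n$ that is an image of $\I$ of the following kind. In Definition~\ref{def:image}, each $D'_x$ is the algebra $D_{S(x)}$, each $\beta_x$ is the identity, and in case (i) the map $S$ is injective on $\Var(C')$.

A coordinate of a relation is \emph{stable} under a congruence $\theta$ if changing it within its $\theta$-class never leaves the relation. A congruence $\theta$ of $A$ is \emph{irreducible} if there is a least subalgebra $\theta^*$ of $A^2$ that properly contains $\theta$ and has both coordinates stable under $\theta$. It is \emph{perfect linear} if, in addition, there are a prime $p\mid n-1$ and a subalgebra $\zeta\le A\times A\times\mathbf Z_p$ such that
$$\pr_{1,2}\zeta=\theta^*,\qquad\text{and}\qquad(a,b)\in\theta\iff c=0\quad\text{for all }(a,b,c)\in\zeta.$$
A \emph{bridge} from a congruence $\theta_1$ of $A_1$ to a congruence $\theta_2$ of $A_2$ is a subalgebra $B\le A_1^2\times A_2^2$ such that
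\begin{itemize}
\item its first two coordinates are stable under $\theta_1$, and its last two under $\theta_2$;
\item $\pr_{1,2}B\supsetneq\theta_1$ and $\pr_{3,4}B\supsetneq\theta_2$;
\item $(a_1,a_2)\in\theta_1\iff(a_3,a_4)\in\theta_2$ for all $(a_1,a_2,a_3,a_4)\in B$.
\end{itemize}

\begin{thm}[{Zhuk \cite[Theorem~41 and Section~3.2]{Zhuk24}}]\label{thm:zhuk}
Let $\I$ be a crucial, cycle-consistent, irreducible instance over $\W_n$. Then $\I$ has an expanded covering $\Upsilon$ whose solution set is not subdirect and which has the following properties.
\begin{enumerate}
\item[(a)] For every constraint $C$ of $\Upsilon$ and every $x\in\Var(C)$, the coordinate $x$ of $C$ is stable under a perfect linear congruence $\theta_{C,x}$ of $D_x$.
\item[(b)] There is a bridge between any two of the congruences $\theta_{C,x}$.
\end{enumerate}
\end{thm}

In the terminology of~\cite{Zhuk24}, we apply Theorem~41 to the trivial reduction $D^{(1)}=D$. The alternative in which $\I$ has a subdirect solution set is excluded. So some expanded covering has a linked \emph{connected} subinstance $\Upsilon$ whose solution set is not subdirect. This subinstance is itself an expanded covering, and hence cycle-consistent. Items (a) and (b) are the properties of such instances established there, with $\theta_{C,x}=\mathrm{Con}(C,x)$. An earlier form of the theorem is in~\cite[Section~9]{Zhuk20}.

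We use (a) and (b) only through the following consequence.

\begin{lem}\label{lem:central}
For $\Upsilon$ as in Theorem~\ref{thm:zhuk}, there are a prime $p\mid n-1$ and congruences $\mu_x$ of the domains $D_x$, none of them the equality relation, with the following property. Let $t(u,y_1,\dots,y_l)$ be a term that equals $u$ in $\mathbf Z_p$. Let $C$ be a constraint, let $a\in C$, and let each of the tuples $b^1,\dots,b^l$ be coordinatewise $\mu$-related to a tuple of $C$. Then $t(a,b^1,\dots,b^l)\in C$.
\end{lem}

\begin{proof}
Step 1: all the congruences $\theta_{C,x}$ have the same prime. Take two of them, $\theta_1$ and $\theta_2$, with relations $\zeta_1,\zeta_2$, primes $p_1,p_2$, and a bridge $B$. We have $\pr_{1,2}B\supseteq\theta_1^*$. Let $B'$ consist of the tuples of $B$ whose first two entries form a pair in $\theta_1^*$. Then $\pr_{3,4}B'$ is stable under $\theta_2$ and properly contains $\theta_2$, so it contains $\theta_2^*$. Therefore
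$$G=\{(c_1,c_2):(a_1,a_2,c_1)\in\zeta_1,\ (a_3,a_4,c_2)\in\zeta_2\text{ for some }(a_1,a_2,a_3,a_4)\in B\}$$
contains $(0,0)$ and a nonzero pair. It is closed under $w$, and hence under addition. Its members satisfy $c_1=0\iff c_2=0$. Multiplying a nonzero pair by $p_1$ shows that $p_1=p_2$. Call this prime $p$.

Step 2: the congruences $\mu_x$. Each $D_x$ has at least two elements, because it has an irreducible congruence. Let $\rho$ be minimal among the subalgebras of $D_x^2$ that properly contain the equality relation. Let $\mu_x$ be the equivalence relation generated by $\rho$. It is a congruence, since $\rho$ is a reflexive subalgebra.

We claim that $\rho\subseteq\theta^*$ for every $\theta=\theta_{C,x}$. This is clear if $\rho\subseteq\theta$. Otherwise $\theta\circ\rho\circ\theta$ contains $\theta^*$. A pair in $\theta^*\setminus\theta$ is then coordinatewise $\theta$-related to a pair in $\rho$, and the latter also lies in $\theta^*\setminus\theta$. By minimality, $\rho\cap\theta^*=\rho$.

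Step 3: the term $t$. Let $\theta=\theta_{C,x}$, with relation $\zeta$. Take $u\in D_x$ and pairs $(y_j,y'_j)\in\rho$. Then $\zeta$ contains $(u,u,0)$ and some triples $(y_j,y'_j,c_j)$. Applying $t$ to these triples gives a triple with last entry $0$. Hence
$$t(u,y_1,\dots,y_l)\mathrel\theta t(u,y'_1,\dots,y'_l).$$
Changing one argument at a time along a chain, we get the same conclusion for pairs in $\mu_x$. Now choose $c^j\in C$ that is $\mu$-related to $b^j$. The tuple $t(a,c^1,\dots,c^l)$ lies in $C$, and at each $x$ it is $\theta_{C,x}$-related to $t(a,b^1,\dots,b^l)$. The claim follows from stability.
\end{proof}

\subsection{The induction}

The \emph{rank} of an instance over $\W_n$ is the largest size of a non-cancellative domain, or $1$ if there is none. Reductions do not increase the rank. For $1\le M\le N$ put $k_M=N^5-2(N-M)$. After replacing $w$ by $\hat w$, Theorem~\ref{thm:main} is the case $M=N$ of the following statement.

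\begin{prop}
Let $n\ge3$, and let $\I$ be an instance over $\W_n$ with domains of size at most $N$ and rank at most $M$. If $\I$ passes a level $k\ge k_M$, then it has a solution.
\end{prop}

\begin{proof}
We use induction on $M$, for all $n$ simultaneously. The case $M=1$ is Lemma~\ref{lem:base}, since $k_1\ge N^5/16$. Let $M\ge2$, and suppose that $\I$ has no solution. By Lemma~\ref{lem:closure}(c) we may assume that $\I$ is $k$-tight. By parts (a) and (b), we may then also assume that it is crucial.

Step 1: $\I$ is cycle-consistent. Given $a\in D_x$, Lemma~\ref{lem:closure}(d) and (b) give a 1-consistent reduction in which $x$ has domain $\{a\}$. Starting from $a$, we can follow any closed sequence of constraints inside this reduction, and we necessarily return to $a$.

Step 2: $\I$ is irreducible. Let $\I'$ consist of projections of constraints of $\I$ and be neither fragmented nor linked. It is an image of $\I$, so it is $k$-tight. Given a vertex $(x,a)$ of its point graph, take a $(k-1)$-tight reduction of $\I'$ with domains $D'_y$ and $D'_x=\{a\}$.

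This reduction is 1-consistent and not fragmented, so all its vertices lie in the component of $(x,a)$. For the same reasons, every component of the point graph of $\I'$ meets every domain $D_y$. There are at least two components, so $D'_y\subsetneq D_y$ for all $y$. The reduction therefore has rank at most $M-1$, and it has a solution by induction. Hence the solution set of $\I'$ is subdirect.

Step 3: solving a quotient. Take $\Upsilon$ from Theorem~\ref{thm:zhuk}, and $p$ and $\mu_x$ from Lemma~\ref{lem:central}. The instance $\Upsilon$ is $k$-tight and has rank at most $M$. Apply Lemma~\ref{lem:closure}(d) to a value that occurs in no solution. We obtain an unsolvable $(k-1)$-tight reduction $\Upsilon'$ of $\Upsilon$. Denote its domains by $A_x$.

Let $\Upsilon'/\mu$ be the quotient of $\Upsilon'$ by the restrictions of the congruences $\mu_x$. It is an image of $\Upsilon'$, so it is $(k-1)$-tight. If $A_x/\mu_x$ is not cancellative, then neither is $D_x$, and
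$$|A_x/\mu_x|\le|D_x/\mu_x|<|D_x|\le M.$$
So $\Upsilon'/\mu$ has rank at most $M-1$. As $k-2\ge k_{M-1}$, Lemma~\ref{lem:closure}(d) and the induction hypothesis show that its solution set is subdirect.

Step 4: building a retraction. Suppose that $A_x$ is not $p$-cancellative. Then some polynomial $t_0(u,b_1,\dots,b_l)$ of $A_x$, with coefficient $1$ modulo $p$, is not a permutation. In $\mathbf Z_p$, the term $t_0$ is $u$ plus a linear form in the other variables. So its $p$-fold iterate $t$ in $u$ equals $u$ in $\mathbf Z_p$, and $t(u,b_1,\dots,b_l)$ is still not a permutation of $A_x$.

By Step 3, there are assignments $b^1,\dots,b^l\in\prod_yA_y$ that represent solutions of $\Upsilon'/\mu$ and satisfy $b^j_x=b_j$. By Lemma~\ref{lem:central}, the maps
$$A_y\to A_y,\qquad u\mapsto t(u,b^1_y,\dots,b^l_y)$$
form a unary polymorphism of $\Upsilon'$. It is not injective on $A_x$.

Compose these polymorphisms over all such $x$, and take the $N!$-th power. We obtain a unary polymorphism $e=(e_x)$ of $\Upsilon'$ such that each $e_x$ is a polynomial retraction, and $e_x$ is the identity only if $A_x$ is $p$-cancellative.

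Step 5: the retract has smaller rank. Let $\Theta$ have the domains $e_x(A_x)$ and the constraints $e(C)$, where $C$ ranges over the constraints of $\Upsilon'$. It is an image of $\Upsilon'$, so it passes level $k-1$. It has no solution, because $e(C)\subseteq C$. The operations $w'=e_x\circ w$ form an idempotent WNU polymorphism of $\Theta$. Using $\hat w'$, we regard $\Theta$ as an instance over $\W_{n^{N!}}$.

Suppose that $|e_x(A_x)|\ge M$. If $|A_x|=M$, then $e_x$ is the identity, so $A_x$ is $p$-cancellative. If $|A_x|>M$, then $A_x$ is cancellative by the bound on the rank, and the nonconstant map $e_x$ is the identity by Lemma~\ref{lem:canc}(b). In both cases the domain of $x$ in $\Theta$ is $(A_x,\hat w)$, which is cancellative. So $\Theta$ has rank at most $M-1$, and it has a solution by induction. This contradiction completes the proof.
\end{proof}

\section{Fixed-template CSP}

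\subsection{Cohomological consistency and rank logic}

Consider the LC instance whose variables are the sets of at most $K$ variables of $\I$. The domain of a set consists of the partial solutions on it, and the constraint maps are restrictions. \emph{Cohomological $K$-consistency}~\cite{OC} repeatedly deletes partial solutions. When it accepts, the remaining sets are nonempty and satisfy the definition of a singleton family with integer weights in place of weights in $\Z_p$.

\begin{cor}\label{cor:cohom}
Let $\mathbb A$ be a relational structure with at most $N$ elements and finitely many relations, each of arity at most $r$. Suppose that $\mathbb A$ has a WNU polymorphism. Then
\begin{enumerate}
\item[(a)] an instance of $\mathrm{CSP}(\mathbb A)$ passes level $N^5$ if and only if it has a solution;
\item[(b)] cohomological $rN^5$-consistency solves $\mathrm{CSP}(\mathbb A)$;
\item[(c)] $\mathrm{CSP}(\mathbb A)$ is definable in fixed-point logic with rank operators~\cite{DGHL} over the fields $\Z_p$, $p\le N$.
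\end{enumerate}
\end{cor}

\begin{proof}
Put $k=N^5$. For (a), let $g$ be a retraction of $\mathbb A$ onto its core, and let $w$ be the WNU. The map $a\mapsto g(w(a,\dots,a))$ is an automorphism of the core. Composing $g\circ w$ with its inverse gives an idempotent WNU polymorphism of the core. Interpreting an instance in the core gives an image of it with the same answer. Now apply Lemma~\ref{lem:closure}(a) and Theorem~\ref{thm:main}.

For (b), solvable instances are always accepted. For the converse we use the translation from~\cite[Theorem~6.7]{BHZ}. Send a tuple $\bar y$ of $k$ items to the set $S(\bar y)$ of the at most $rk$ variables that occur in it. Let $\beta_{\bar y}$ send a partial solution on $S(\bar y)$ to the tuple of its values on these items. These maps turn restrictions into the constraint maps of $\pow_k\lc(\I)$. Reduce the integer weights modulo each prime and push them forward, as in Lemma~\ref{lem:closure}(a). This shows that an accepted instance passes level $k$.

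For (c), the points of $\pow_k\lc(\I)$ can be coded by tuples of variables of bounded length, with labels from a fixed finite set. The linear system that tests a point is first-order definable from that point and the set of deleted points. Its solvability is an equality of two ranks. The final set of deleted points is thus an inflationary fixed point in this logic, and acceptance is a first-order property of it.
\end{proof}

\subsection{Growth of the level}

Finally, we show that a polynomial dependence on $N$ is necessary in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:grow}
Let $p$ be a prime, $N=p^2$, and $2k\le p-1$. Then the unsolvable linear system from Proposition~\ref{prop:lower} passes level $k$.
\end{prop}

\begin{proof}
For a tuple $\bar y$ of at most $2k$ items, consider the assignments to the cells occurring in $\bar y$ that satisfy the lines in $\bar y$. Let $H_{\bar y}$ be the set of their tuples of values on $\bar y$.

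View the cells as the edges of the complete bipartite graph on the lines. This graph stays connected when the vertices and edges listed in $\bar y$ are deleted. Working along a spanning tree from the leaves, we can extend any member of $H_{\bar y}$ to an assignment that satisfies all lines but one. The exceptional line can be any line outside $\bar y$. The same holds for the homogeneous system, where the last equation follows from the others.

This has two consequences. First, the constraint maps on level $2k$ are surjective affine maps between the sets $H_{\bar y}$, whose sizes are powers of $p$. So uniform weights form a $\cZ_q$-solution for every prime $q\ne p$. Second, the solutions of the homogeneous system act transitively on each $H_{\bar y}$, by translations that commute with all constraint maps.

The $\cZ_p$-solution on level $2k$ from Proposition~\ref{prop:lower} is also supported in $H$. Indeed, if two points disagree on a cell, then the product of their polynomials is, up to sign, zero or one of \eqref{eq:php}.

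So for every prime there is a solution $f$ on level $2k$ supported in $H$. Let $\bar y$ have length $k$ and let $\bar d\in H_{\bar y}$. After a translation, $c=f_{\bar y\bar y}(\bar d,\bar d)$ is nonzero. As in Lemma~\ref{lem:closure}(d), the functions $f'_{\bar z}=c^{-1}f_{\bar y\bar z}(\bar d,\cdot)$ form a solution on level $k$. It is supported in $H$ and satisfies $f'_{\bar y}=\delta_{\bar d}$. Hence the sets $H_{\bar y}$ form a singleton family on level $k$.
\end{proof}

\end{document}
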